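\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\def\IR{\mathbb R}\def\IC{\mathbb C}\def\ID{\mathbb D}\def\IP{\mathbb P}
\def\zbar{{\overline z}}
\def\avint{-\!\!\!\!\!\!\int}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Regularity and stationarity for weak extremals of conformally invariant energies.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider $W^{1,2}$ weak solutions of the Euler--Lagrange system of
\[ \mathsf E_F(u)=\int_\Omega F(Du)\,dz,\qquad u:\Omega\subset\IC\to\IR^m, \]
where $F$ is conformally invariant and uniformly rank-one convex, but need not be convex.

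For $m=2$ Guerra and Tione proved smoothness off a discrete set, provided that $F$ is polyconvex and frame indifferent and that $u$ also solves the inner variational equation. We remove these three hypotheses and obtain regularity everywhere. Every weak solution is $C^{1,\alpha}$ and has a holomorphic Hopf differential. If $F$ is smooth away from $0$, solutions are smooth off a discrete set and are $C^{2,\alpha}$ for all $\alpha<1$, but need not be $C^3$. For frame indifferent $F$ we prove $C^{1,\alpha}$ regularity in every target dimension.
\end{abstract}

\section{Introduction}

Write $R_h$ for the $2\times2$ matrix of multiplication by $h\in\IC$. An integrand $F:\IR^{m\times2}\to\IR$ is {\em admissible} if
\begin{enumerate}
\item it is conformally invariant, $F(AR_h)=|h|^2F(A)$ for all $A$ and $h$,
\item it is differentiable and $F'$ is Lipschitz, with constant $L$, and
\item there is $\lambda>0$ such that, for all $A$ and all $N$ of rank one,
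\begin{equation}\label{LH}
\langle F'(A+N)-F'(A),N\rangle\geq\lambda|N|^2 .
\end{equation}
\end{enumerate}
We call $F$ {\em smooth} if it is $C^\infty$ away from $A=0$. Being homogeneous of degree two, $F$ is $C^2$ at $0$ only if it is quadratic. We call $F$ {\em frame indifferent} if $F(OA)=F(A)$ for all orthogonal $O$. An example from \cite{GT} is
\[ F(A)=\sqrt{\varepsilon|A|^4+(\det A)^2}, \]
which is not convex for small $\varepsilon>0$. The energies dual to mean distortion functionals of linear growth are also of this kind, \cite[\S1.3]{GT}.

\subsection{The two variational equations.}

A {\em weak extremal} in a domain $\Omega\subset\IC$ is a distributional solution $u\in W^{1,2}_{loc}(\Omega,\IR^m)$ of the outer variational equation
\begin{equation}\label{outer}
\dv F'(Du)=0 .
\end{equation}
It is {\em stationary} if it also solves the inner variational equation
\begin{equation}\label{inner}
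\dv T(Du)=0,\qquad T(A)=F(A)I-A^TF'(A).
\end{equation}
Conformal invariance makes $T$ symmetric and trace free. So (\ref{inner}) says that the Hopf differential $T_{11}-iT_{12}$ is holomorphic.

Hildebrandt \cite{Hi} conjectured that weak extremals of conformally invariant energies in two variables are regular. Rivi\`ere \cite{R} proved this for $C^2$ Lagrangians $F(u,Du)$, which are quadratic in the gradient by a theorem of Gr\"uter \cite{Gru}. Following that conjecture, Guerra and Tione \cite{GT} began the study of non-quadratic integrands, which are in general non-convex. For these the question is as follows.

\begin{problem}\label{prob}
Are the weak extremals of an admissible integrand $C^1$? Are they stationary?
\end{problem}

Two results describe what was known. The first is due to Sz\'ekelyhidi \cite{Sz}, after M\"uller and \v Sver\'ak \cite{MS}. It shows that conditions 2 and 3 alone give nothing.

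\begin{theorem}
There is a $C^\infty$ strongly polyconvex integrand on $\IR^{2\times2}$, with bounded second derivatives, that has a Lipschitz weak extremal which is nowhere $C^1$.
\end{theorem}

The second is the main result of \cite{GT}.

\begin{theorem}\label{GTthm}
Let $m=2$, let $F$ be admissible, smooth, strongly polyconvex and frame indifferent, and let $u$ be stationary. Then $u$ is smooth outside a discrete set $\Sigma$. If $\det Du\geq0$ then $u\in C^1$, and if moreover $u$ is a homeomorphism then it is a diffeomorphism off $\Sigma$.
\end{theorem}

That proof starts from the Hopf differential, so it does not apply to weak extremals. For these, the one positive result for non-convex integrands recorded in \cite[\S1.1]{GT} is the theorem of Hirsch, Mooney and Tione \cite{HMT} on the area integrand. Without conformal invariance even minimisers of polyconvex energies in two variables can be singular, \cite{GT2}.

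Our first theorem settles Problem \ref{prob} for maps of the plane.

\begin{theorem}\label{main1}
Let $m=2$, let $F$ be admissible and let $u$ be a nonconstant weak extremal. Near each $z_0\in\Omega$,
\begin{equation}\label{rep}
u_z=(z-z_0)^{k-1}\,\Xi(z),
\end{equation}
where $k\geq1$ is an integer and $\Xi$ is a nowhere vanishing $\IC^2$-valued function in $W^{1,p}$ for some $p>2$. In particular $u$ is locally in $W^{2,p}\subset C^{1,1-2/p}$, the zeros of $Du$ are isolated, and $u$ is stationary.
\end{theorem}

The theorems of Lewy and of Rad\'o, Kneser and Choquet follow. The first of them removes the set $\Sigma$ from the last assertion of Theorem \ref{GTthm}.

\begin{corollary}\label{cor}
In Theorem \ref{main1}, $\det Du\neq0$ at every point near which $u$ is injective. If $\Omega=\ID$, $u\in C(\overline\ID)$, and $u$ maps the circle homeomorphically onto the boundary of a convex domain, then $u$ is a diffeomorphism of $\ID$ onto that domain.
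\end{corollary}

It is suggested in \cite{GT} that stationary points need not be smooth everywhere. We confirm this and locate the threshold.

\begin{theorem}\label{main2}
Let $m=2$ and let $F$ be admissible and smooth. Every weak extremal is $C^\infty$ where $Du\neq0$, and is $C^{2,\alpha}_{loc}(\Omega)$ for every $\alpha<1$. If $F$ is also frame indifferent and is not a multiple of $|A|^2$, then some weak extremal is not $C^3$.
\end{theorem}

Frame indifference lets us raise the dimension of the target.

\begin{theorem}\label{main3}
Let $m\geq2$ and let $F$ be admissible, smooth and frame indifferent. A nonconstant weak extremal is locally in $W^{2,p}$ for some $p>2$ and is stationary. It is $C^\infty$ off the set $\{Du=0\}$, which is discrete.
\end{theorem}

We do not treat integrands that depend on $u$, nor targets of dimension $m\geq3$ without frame indifference.

The method comes from Martin and Yao \cite{MY}. They rewrite the inner variational equation of a conformally invariant energy as a nonlinear Beltrami equation, bound its ellipticity, and conclude that the difference of two solutions is quasiregular, so that Stoilow factorisation applies. We carry out this scheme for the outer equation. The new observation is Lemma \ref{planes}: the difference between $u$ and a linear solution is quasiregular once it is taken {\em modulo conformal reparametrisation} of the linear solution.

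The planes in that lemma form an elliptic structure in the sense of Gromov \cite{Gro}. Smooth structures of this kind and their differentiable curves were studied by Sikorav \cite{Si} and McKay \cite{McK}. Our structure may be only Lipschitz and our curves start in $W^{1,2}$, so we argue directly. The use of differences and of minors in elliptic differential inclusions goes back to \v Sver\'ak \cite{Sv}, and the proof of Corollary \ref{cor} follows the classical one as adapted in \cite{AN}.

\section{The first order system and its ellipticity.}

Until \S5 we take $m=2$. The notation $a\approx b$ means that $a/b$ is bounded above and below by positive constants. Unless we say otherwise these depend only on $\lambda$ and $L$.

\subsection{Quasiregular mappings.}

A map $f\in W^{1,2}_{loc}$ is $K$-quasiregular if $\|Df\|^2\leq K\det Df$ almost everywhere; constants are allowed. We use the following facts from \cite{AIM}.

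Such maps are continuous and lie in $W^{1,p}_{loc}$ for $p<2K/(K-1)$. A locally bounded family is bounded in these spaces and is normal, with $K$-quasiregular limits. Isolated singularities of bounded quasiregular maps are removable. A nonconstant $f$ on a disk has a Stoilow factorisation, as a holomorphic function composed with a $K$-quasiconformal map. Hence $\det Df>0$ almost everywhere and $f$ has a local degree $\deg(f,z)\geq1$. The branch points are isolated, and we count them with multiplicity $\deg(f,z)-1$.

\begin{lemma}\label{hur}
Let $K$-quasiregular maps $f_j$ converge locally uniformly on a disk to a nonconstant map $f$.
\begin{enumerate}
\item[(a)] If $\Delta$ is a relatively compact subdisk with no branch point of $f$ on its boundary, then $f_j$ and $f$ have equally many branch points in $\Delta$ for large $j$.
\item[(b)] If $f$ is injective near $z$, then on some fixed neighbourhood of $z$ all the $f_j$ with $j$ large are injective.
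\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} Write $f_j=\varphi_j\circ\chi_j$ with $\varphi_j$ holomorphic and $\chi_j$ a normalised $K$-quasiconformal self-map of the disk. Along a subsequence $\chi_j$, $\chi_j^{-1}$ and $\varphi_j$ converge locally uniformly. Both claims then follow from the corresponding theorems of Hurwitz for holomorphic functions. \hfill$\Box$

\subsection{A sphere of quasiregular projections.}

Define the $4\times2$ matrix
\[ Z(A)=\begin{pmatrix}A\\ F'(A)R_i\end{pmatrix}. \]
Equation (\ref{outer}) says that the rows of $F'(Du)R_i$ are curl free. So on a disk $u$ is a weak extremal if and only if there is $w$ such that $U=(u,w)\in W^{1,2}_{loc}$ solves
\begin{equation}\label{sys}
DU=Z(Du).
\end{equation}
Differentiating condition 1 gives $F'(AR_h)=F'(A)R_h$, and so
\begin{equation}\label{equi}
Z(AR_h)=Z(A)R_h .
\end{equation}

The products $AR_h$ make $\IR^{2\times2}$ a complex vector space. The map $A\mapsto\frac12(Ae_1-iAe_2)$, which sends $Du$ to $u_z$, identifies it with $\IC^2$. Let $\IP$ be the sphere of its complex lines $\ell$, with the metric $d(\ell,\ell')=\dist(A,\ell')/|A|$, where $0\neq A\in\ell$.

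By (\ref{equi}), $Z$ is real linear on each line $\ell$, and all $Z(B)$ with $0\neq B\in\ell$ have the same range $\Pi_\ell\subset\IR^4$. Moreover $\Pi_\ell=\{Z(B)n:B\in\ell\}$ for each fixed $n\neq0$. Let $\pi_\ell$ be the orthogonal projection onto $\Pi_\ell^\perp$.

\begin{lemma}\label{planes}
Each $\Pi_\ell$ is a plane, and these planes cover $\IR^4$. For all unit vectors $n$,
\begin{equation}\label{key}
|(Z(A)-Z(B))n|\approx|A-B|,\qquad |\pi_\ell Z(A)n|\approx\dist(A,\ell).
\end{equation}
With a suitable orientation of $\Pi_\ell^\perp$, the map
\[ f_\ell=\pi_\ell\circ U \]
is $K$-quasiregular for every solution of (\ref{sys}), where $K=K(\lambda,L)$.
\end{lemma}
\noindent{\bf Proof.} Since $Z(A)n=Z(AR_n)e_1$, we may take $n=e_1$, and then
\[ Z(A)e_1=(Ae_1,F'(A)e_2). \]
Fix the first column of $A$. By (\ref{LH}), $F'(A)e_2$ is a Lipschitz and strongly monotone function of the second column, so it is a bijection of $\IR^2$. Thus $A\mapsto Z(A)e_1$ is onto, and the $\Pi_\ell$ cover $\IR^4$.

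Let $A'$ have the first column of $A$ and the second column of $B$. Then $|A'-B|=|(A-B)e_1|$ and
\[ \lambda|A-A'|\leq|(F'(A)-F'(A'))e_2|\leq|(F'(A)-F'(B))e_2|+L|A'-B| . \]
This gives the lower bound in the first estimate of (\ref{key}), and condition 2 gives the upper bound. Taking $B=0$ shows that $Z(A)$ has rank two when $A\neq0$. Minimising over $B\in\ell$ gives the second estimate.

So both singular values of $\pi_\ell Z(A)$ are comparable to $\dist(A,\ell)$. Its determinant therefore has no zero on the complement of $\ell$. That complement is connected, so the determinant has one sign there, and we choose the orientation that makes it positive. Finally $Df_\ell=\pi_\ell Z(Du)$. \hfill$\Box$

\medskip

In particular $U$ is continuous, because distinct planes $\Pi_\ell$ are transverse. We identify $\Pi_\ell^\perp$ isometrically with $\IC$. Locally this can be done continuously in $\ell$, so Lemma \ref{hur} applies to the family $f_\ell$.

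If $0\neq B\in\ell$ and $\varphi$ is holomorphic, then $U=Z(B)\varphi$ solves (\ref{sys}) and $f_\ell=0$. Conversely suppose $f_\ell$ is constant. Then $U=Z(B)\varphi+{\rm const}$ for some $\varphi\in W^{1,2}_{loc}$, and $Du=BR_h$ almost everywhere for some function $h$. It follows that $D\varphi=R_h$, so $\varphi$ is holomorphic. We call these solutions {\em elementary}.

\subsection{The nonlinear Beltrami equation.}

Split $\IR^4$ orthogonally into two planes with coordinates $X$ and $Y$. Let $\mathcal O\subset\IP$ be a closed disk such that $\Pi_\ell$ is a graph $Y=M_\ell X$ for each $\ell\in\mathcal O$.

\begin{lemma}\label{belt}
With constants depending also on $\mathcal O$ and the splitting,
\begin{equation}\label{ell}
|(M_\ell-M_{\ell'})\xi|\approx d(\ell,\ell')\,|\xi|,\qquad \ell,\ell'\in\mathcal O,\quad \xi\in\IR^2 .
\end{equation}
We can orient the $Y$-plane so that $\det(M_\ell-M_{\ell'})>0$ whenever $\ell\neq\ell'$.
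\end{lemma}
\noindent{\bf Proof.} The slopes $M_\ell$ are bounded. So the left side of (\ref{ell}) is comparable to the distance from $(\xi,M_\ell\xi)$ to $\Pi_{\ell'}$. This vector equals $Z(A)e_1$ for some $A\in\ell$ with $|A|\approx|\xi|$, and (\ref{ell}) follows from (\ref{key}). The determinant is then nonzero on the set of pairs of distinct points of $\mathcal O$, which is connected. \hfill$\Box$

\medskip

Thus $G=M_\ell e_1$ is a bi-Lipschitz coordinate on $\mathcal O$, and $M_\ell e_2=H(G)$ for a Lipschitz function $H$. A graph $Y=\phi(X)$ whose tangent planes are $\Pi_\ell$, $\ell\in\mathcal O$, solves
\begin{equation}\label{B}
\partial_2\phi=H(\partial_1\phi).
\end{equation}
By Lemma \ref{belt}, the difference of two Lipschitz solutions of (\ref{B}) is $K'$-quasiregular, with $K'$ independent of the solutions.

If $F$ is smooth then $\ell\mapsto M_\ell$ is smooth, and by (\ref{ell}) so is $H$. Lemma \ref{belt} gives $\det(v,H'(G)v)>0$ for $v\neq0$, so $H'(G)$ has no real eigenvalue. Given $G_0$, we can therefore change coordinates linearly in the $Y$-plane so that
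\begin{equation}\label{tau}
H'(G_0)=R_\tau,\quad \tau\notin\IR. \qquad\mbox{We then put}\quad \tilde X=X_1+\tau X_2 .
\end{equation}

\section{Regularity; proof of Theorem \ref{main1}.}

We work in a disk centred at $z_0$, and show that either $u$ is constant near $z_0$ or (\ref{rep}) holds. The set where $u$ is locally constant is then open and closed, so the first case cannot occur. For elementary solutions the claim is clear. Hence we assume that no $f_\ell$ is constant.

\subsection{The tangent plane is continuous.}

Choose $\ell_0\in\IP$ to {\em minimise} $\deg(f_\ell,z_0)$, and let $k$ be the minimum. Take a disk $\Delta$ about $z_0$ whose closure contains no other branch point of $f_{\ell_0}$. By Lemma \ref{hur}(a) there is $\delta>0$ such that $f_\ell$ has exactly $k-1$ branch points in $\Delta$ for every $\ell$ in
\[ \mathcal V=\{\ell: d(\ell,\ell_0)\leq\delta\}. \]
By minimality all of these lie at $z_0$. So no $f_\ell$ with $\ell\in\mathcal V$ is branched in $\Delta^*=\Delta\setminus\{z_0\}$. By Lemma \ref{hur}(b) and the compactness of $\mathcal V$, each point of $\Delta^*$ has a neighbourhood $W$ on which all these maps are injective.

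Let $z,z'\in W$ be distinct. The vector $v=U(z)-U(z')$ lies in some $\Pi_\ell$, which means that $f_\ell(z)=f_\ell(z')$. Hence $\ell\notin\mathcal V$, and (\ref{key}) gives
\[ |\pi_{\ell_0}v|\geq c\,\delta|v| . \]
Put $X=f_{\ell_0}$ and let $Y$ be the component of $U$ in $\Pi_{\ell_0}$. We have shown that $Y=\phi\circ X$ on $W$, where $\phi$ is Lipschitz with constant $C/\delta$. This constant does not depend on $W$.

Since $X$ is quasiconformal on $W$, the chain rule holds almost everywhere and $Du\neq0$ almost everywhere. Let $g(z)\in\IP$ be the line through $Du(z)$. From $|DY|\leq C\delta^{-1}|DX|$ and (\ref{key}) we see that $g$ takes its values in a closed disk
\[ \mathcal O=\{\ell: d(\ell,\ell_0)\geq c'\delta\}, \]
and $D\phi\circ X=M_g$ almost everywhere. So $\phi$ and its translates solve (\ref{B}).

The difference quotients of $\phi$ are therefore $K'$-quasiregular. They are uniformly bounded, so $\partial_1\phi$ is $K'$-quasiregular too. Thus
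\[ G:=M_ge_1=\partial_1\phi\circ X \]
is a bounded $KK'$-quasiregular map on all of $\Delta^*$, and it extends quasiregularly to $\Delta$. By (\ref{ell}), $g$ is a Lipschitz function of $G$. Hence $g$ is continuous and lies in $W^{1,p}_{loc}(\Delta)$ for some $p>2$.

\subsection{The parametrisation.}\label{par}

Choose $s(\ell)\in\ell\setminus\{0\}$ depending smoothly on $\ell$ near $g(z_0)$. Near $z_0$ we have $Du=s(g)R_h$ for some function $h$, and so
\begin{equation}\label{DX}
DX=S\,R_h,\qquad S=\pi_{\ell_0}Z(s(g))\in W^{1,p}.
\end{equation}
The matrix $S(z_0)$ is invertible. Put $\hat X=S(z_0)^{-1}X$ and write $S(z_0)^{-1}S\,\xi=a\xi+b\overline\xi$. Then $a(z_0)=1$, $b(z_0)=0$, $\hat X_z=ah$, and
\[ \hat X_\zbar=\nu\,\overline{\hat X_z},\qquad \nu=b/\overline a\in W^{1,p},\quad \nu(z_0)=0 . \]

As $\nu$ is H\"older continuous, $\hat X$ is $C^1$ by the Schauder estimates, \cite[Chapter 15]{AIM}. The difference quotients of $\hat X$ then solve an equation of the same form whose inhomogeneous term is bounded in $L^p$. Since $\nu$ is small near $z_0$, the $L^p$ bound for the Beurling transform gives $\hat X\in W^{2,p}$ there.

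So $\psi=\hat X_z$ satisfies $\psi_\zbar=\nu_z\overline\psi+\nu\,\overline{\psi_\zbar}$. Where $|\nu|\leq\frac12$ this yields
\[ |\psi_\zbar|\leq2|\nu_z|\,|\psi| . \]
We now apply the similarity principle of Bers and Vekua. Let $\sigma\in W^{1,p}$ be the Cauchy transform of $\psi_\zbar/\psi$, taken on a small disk and with the quotient set to $0$ where $\psi=0$. Then $e^{-\sigma}\psi$ is holomorphic and not identically zero. So $h=\psi/a$ is a power of $z-z_0$ times a nonvanishing $W^{1,p}$ function. The exponent is $k-1$, because $X$ has local degree $k$. As $Du=s(g)R_h$, this proves (\ref{rep}).

Finally $u\in W^{2,p}$ and $F'$ is Lipschitz, so the chain rule and (\ref{outer}) give
\[ \partial_j\big(F(Du)\big)=\langle F'(Du),D\partial_ju\rangle=\dv\big(F'(Du)^T\partial_ju\big). \]
This is (\ref{inner}). \hfill$\Box$

\medskip

If $f_\ell$ is injective near $z_0$, we may take $\ell_0=\ell$ and $k=1$ above, and then $Df_\ell(z_0)$ is invertible. For elementary solutions the same conclusion is immediate. We record this as
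\begin{equation}\label{crit}
Du(z_0)\in\ell\quad\Longrightarrow\quad f_\ell\mbox{ is constant or is branched at }z_0 .
\end{equation}

\noindent{\bf Proof of Corollary \ref{cor}.} Suppose $e^TDu(z_0)=0$ for a unit vector $e$, and let $\ell=\{A:e^TA=0\}$. Then $(e,0)\in\Pi_\ell^\perp$, so $e\cdot u$ is a coordinate of $f_\ell$. By (\ref{crit}), after a homeomorphic change of variable near $z_0$ the function $e\cdot(u-u(z_0))$ is either $0$ or ${\rm Re}\,z^j$ with $j\geq2$. Neither is possible for a coordinate of a local homeomorphism. This proves the first claim.

In the second claim each $e\cdot u$ is nonconstant. As a coordinate of a quasiregular map it obeys the strong maximum and minimum principles. The alternating sectors of ${\rm Re}\,z^j$ would therefore extend to the circle and give at least four changes of sign there. An affine function changes sign at most twice on a convex curve, so $\det Du\neq0$ throughout $\ID$. By the maximum principle $u$ maps $\ID$ properly into the convex domain. A proper local diffeomorphism into a simply connected domain is a diffeomorphism onto it. \hfill$\Box$

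\section{The optimal regularity: proof of Theorem \ref{main2}.}

\subsection{The $C^{2,\alpha}$ estimate.}

Where $Du\neq0$, the map $u$ is a $C^{1,\alpha}$ solution of a smooth system satisfying the Legendre--Hadamard condition. It is $C^\infty$ there by Schauder theory, \cite[Chapter 5]{GM}. It remains to treat a point, say $z_0=0$, at which $k\geq2$. We may assume that $u$ is not elementary and that $U(0)=0$.

Use (\ref{tau}) with $G_0=G(0)$. Differentiating (\ref{B}) gives $\partial_2G=H'(G)\,\partial_1G$, the derivatives being taken in $X$. So, as a function of $\tilde X$, the map $G$ has distortion tending to $1$ as $z\to0$.

By (\ref{DX}) we have $|\tilde X|\approx|z|^k$ and $|D\tilde X|\approx|z|^{k-1}$, with constants depending on $u$. Since $\tilde X$ has bounded distortion and local degree $\pm k$, the root $\zeta=\tilde X^{1/k}$ is a bi-Lipschitz coordinate near $0$. For every $\varepsilon>0$, the map $G$ is $(1+\varepsilon)$-quasiregular in $\zeta$ on some neighbourhood of $0$. So for every finite $p$ we have $g\in W^{1,p}$ near $0$. Section \ref{par} now applies with any $p$, and $\Xi\in C^\alpha$ for every $\alpha<1$.

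The polynomial $Q=\frac2k{\rm Re}\,(\Xi(0)z^k)$ is an elementary solution, and $DQ\neq0$ off the origin. By (\ref{rep}), the solutions $u_r(z)=r^{-k}u(rz)$ satisfy
\[ \|u_r-Q\|_{C^{1,\alpha}(\{1/2\leq|z|\leq2\})}=O(r^\alpha). \]
By the Schauder estimates the $u_r$ are bounded in every $C^j$ near the unit circle. So $u_r-Q$ solves a linear Legendre--Hadamard system with uniformly smooth coefficients, and is $O(r^\alpha)$ in every $C^j$ there. In other words
\[ |D^j(u-Q)(z)|\leq C_j|z|^{k+\alpha-j}\qquad\mbox{for all } j. \]
Hence $u\in C^{k,\alpha}\subset C^{2,\alpha}$ near $0$.

\subsection{A solution which is not $C^3$.}

A frame indifferent $F$ depends only on the singular values. Write
\[ F(\diag(s_1,s_2))=s_1s_2\,\psi(\theta),\qquad \theta=\log(s_1/s_2). \]
If $\psi''\sinh\theta=\psi'\cosh\theta$ for all $\theta>0$, then $F=\alpha_1|A|^2+\alpha_2|\det A|$ for some constants, and smoothness forces $\alpha_2=0$. So we may fix $\theta>0$ at which this identity fails. Put $A_0=\diag(e^{\theta/2},e^{-\theta/2})$.

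Use the splitting $(X,Y)=(u,w)$. For $A$ near $A_0$ and $\ell$ the line through $A$, we have $M_\ell=F'(A)R_iA^{-1}$. At $A_0$ this is
\[ M=\begin{pmatrix}0&-t_1\\ t_2&0\end{pmatrix},\qquad t_1=\psi+\psi',\quad t_2=\psi-\psi' . \]
Multiplying $A_0$ on the left by a rotation changes its line and conjugates $M$. So $t_1\neq t_2$ by (\ref{ell}). Differentiating along the rotation, and then in $\theta$, we find that the tangent plane at $M$ to the surface $\{M_\ell\}$ contains
\[ N=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\qquad\mbox{and}\qquad N'=\begin{pmatrix}0&-t_1'\\ t_2'&0\end{pmatrix}. \]

In the coordinates (\ref{tau}), with $G_0=Me_1$, this tangent plane consists of the maps $X\mapsto v\tilde X$, $v\in\IC$. So $N^{-1}N'$ acts on $\tilde X$ as multiplication by a complex number. Write $\tilde X(A_0\xi)=a\xi+b\overline\xi$. If $ab=0$, then
\[ A_0^{-1}N^{-1}N'A_0=-\begin{pmatrix}0&t_1'e^{-\theta}\\ t_2'e^{\theta}&0\end{pmatrix} \]
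is of the form $R_h$. This says that $t_1'e^{-\theta}+t_2'e^\theta=0$, which is the identity we excluded. Hence $ab\neq0$.

We construct a surface with tangent planes $\Pi_\ell$, using $\gamma=G-G_0$ as the parameter. Write $\ell(\gamma)$ for the corresponding line. We need $dY=G\,dX_1+H(G)\,dX_2$, and such a $Y$ exists when
\[ dG\wedge dX_1+dH(G)\wedge dX_2=0 . \]
By (\ref{tau}) this is a linear equation
\[ \tilde X_{\overline\gamma}=\mu\,\tilde X_\gamma+\nu\,\overline{\tilde X_\gamma}, \]
with smooth coefficients vanishing at $\gamma=0$.

After a dilation and a cut-off the coefficients are small in $C^{2,1/2}$. A Neumann series then gives solutions $C^3$-close to each of $\gamma$, $i\gamma$ and $\gamma^2$. Subtract from the last a constant and a real combination of the first two, so that $\tilde X(0)=\tilde X_\gamma(0)=0$. The equation gives $\tilde X_{\overline\gamma}=O(|\gamma|^2)$, and therefore
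\begin{equation}\label{cusp}
\tilde X=c\gamma^2+O(|\gamma|^3),\qquad c\neq0 .
\end{equation}

The matrices $s(\ell(\gamma))^{-1}DX$ have bounded distortion and determinants of one sign for small $\gamma\neq0$. The measurable Riemann mapping theorem gives a quasiconformal coordinate $z$, possibly sense reversing and vanishing at $\gamma=0$, in which these matrices take the form $R_h$. Regard $(u,w)=(X,Y)$ as functions of $z$. Then $Du\in\ell(\gamma)$ and $Dw=M_{\ell(\gamma)}Du=F'(Du)R_i$ almost everywhere. So $u$ is a weak extremal.

In (\ref{rep}), $\Xi$ spans the line $\ell(\gamma)$. Hence $u=A_0(c'z^k)+o(|z|^k)$ with $c'\neq0$, and $k=2$ by (\ref{cusp}). Thus
\[ c\gamma^2=ac'z^2+b\,\overline{c'}\,\zbar^2+o(|z|^2). \]

Suppose $u$ were $C^3$. Then $\Xi=\Xi(0)+q/z+o(|z|)$ for a homogeneous quadratic polynomial $q(z,\zbar)$. Since $\gamma$ is a smooth function of $\Xi$, we would have $\gamma=\rho+o(|z|)$, where $\rho$ is a rational function of $(z,\zbar)$, homogeneous of degree one. This forces $c\rho^2=ac'z^2+b\,\overline{c'}\,\zbar^2$. But $ab\neq0$, so the right side is a product of two non-proportional linear forms and is not a square. \hfill$\Box$

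\section{Higher dimensional targets: proof of Theorem \ref{main3}.}

Define $Z$ and $U=(u,w)$ as before, now with $U$ taking values in $\IR^m\times\IR^m$. Let $e$ be a unit vector. Invariance under reflection in $e^\perp$ shows that $e^TF'(A)=0$ whenever $e^TA=0$. Comparing a general $A$ with $A-ee^TA$ gives
\begin{equation}\label{fe}
|e^TF'(A)|\leq L|e^TA|,\qquad \langle e^TF'(A),e^TA\rangle\geq\lambda|e^TA|^2 .
\end{equation}
So the maps $f_e=e\cdot u-i\,e\cdot w$ are $K$-quasiregular, with $K=K(\lambda,L)$.

Also, if $A$ has range in a plane $P\subset\IR^m$ then so does $F'(A)$. Sections 2 and 3 therefore apply to such matrices, and to weak extremals with values in $P$. For these and for $e\in P$, the map $f_e$ is the map $f_\ell$ belonging to $\ell=\{e^TA=0\}$.

\subsection{Compactness and small excess.}

Let $\ell$ be a complex line of matrices with range in $P$, so that $\Pi_\ell\subset P\times P$. We define three combinations of the $2\times2$ minors of a $2m\times2$ matrix.
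\begin{itemize}
\item $\mathcal N_1$ gives the sum of the Jacobians of the $f_e$, over an orthonormal basis of $P^\perp$.
\item $\mathcal N_2$ is the determinant of the projection to $(P\times P)\cap\Pi_\ell^\perp$, oriented as in Lemma \ref{planes}.
\item $\mathcal N_3$ is the determinant of the projection to $\Pi_\ell$, oriented by the maps $Z(B)$, $0\neq B\in\ell$.
\end{itemize}
Let $B\in\ell$ and let $A$ be arbitrary. Write $A_P$ for the projection of $A$ to $P$, and $A_\ell$ for the point of $\ell$ nearest to $A_P$. We use (\ref{fe}), Lemma \ref{planes}, and the fact that $Z$ is Lipschitz and is linear on $\ell$. Evaluated at $Z(A)-Z(B)$,
\begin{align*}
\mathcal N_1&\geq\lambda|A-A_P|^2,\\
\mathcal N_2&\geq c|A_P-A_\ell|^2-C|A-A_P|^2,\\
\mathcal N_3&\geq c|A_\ell-B|^2-C|A-A_\ell|^2 .
\end{align*}
So a fixed positive combination $\mathcal N=\mathcal N_{P,\ell}$ of the three satisfies
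\begin{equation}\label{null}
|A-B|^2\leq\mathcal N\big(Z(A)-Z(B)\big).
\end{equation}

\begin{lemma}\label{cpt}
\begin{enumerate}
\item[(a)] If solutions $U_j$ of (\ref{sys}) are locally uniformly bounded, then a subsequence converges to a solution, locally uniformly and strongly in $W^{1,2}_{loc}$.
\item[(b)] There is $\varepsilon>0$ with the following property. If $B\neq0$ and $\avint_{\ID(z,r)}|Du-B|^2\leq\varepsilon^2|B|^2$, then on $\ID(z,r/2)$ the map $u$ is smooth and
\[ |Du-B|\leq|B|/2,\qquad |D^2u|\leq C|B|/r . \]
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} (a) Since the $f_e$ are quasiregular, the $U_j$ are bounded in $W^{1,p}_{loc}$ for some $p>2$. Pass to a subsequence for which $U_j\to U=(u,w)$ locally uniformly and $|Du_j|^2\rightharpoonup|Du|^2+\rho$, where $\rho\geq0$. Minors are weakly continuous, so (\ref{null}) gives
\[ \rho\leq\mathcal N_{P,\ell}\big(DU-Z(B)\big)\quad\mbox{almost everywhere.} \]
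By continuity in $(P,\ell,B)$, the exceptional set can be taken independent of them.

At a given point choose $P$ to contain the range of $Du$. By Lemma \ref{planes}, choose $B$ with range in $P$ such that $Z(B)e_1$ is the $P\times P$ component of $DUe_1$. Each minor in $\mathcal N_1$ then has a zero row, and those in $\mathcal N_2$ and $\mathcal N_3$ have a zero column. So $\rho=0$ and the convergence is strong.

(b) Every matrix $B$ lies in some line $\ell$ as above. Multiply (\ref{null}), with $A=Du$, by the square of a cut-off function and integrate the minors by parts. Applying the Sobolev--Poincar\'e inequality to $U-Z(B)z$ we obtain, on concentric disks,
\begin{equation}\label{rh}
\avint_{\ID_r}|Du-B|^2\leq C\Big(\avint_{\ID_{2r}}|Du-B|\Big)^2\qquad\mbox{for every }B .
\end{equation}

We now run an excess decay argument of the type in \cite{E}. Normalise the disk to be $\ID$ and $|B|=1$, and let $E=\|Du-B\|_{L^2(\ID)}\leq1$. We have
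\[ |F'(A)-F'(B)-F''(B)(A-B)|\leq C|A-B|^{4/3}. \]
By the Calder\'on--Zygmund estimate, $u-Bz=v+\omega$, where $\dv(F''(B)Dv)=0$ and $\|D\omega\|_{L^{3/2}}\leq CE^{4/3}$. Interior estimates for $v$ show that $B'=B+Dv(0)$ satisfies $|B'-B|\leq CE$. Together with (\ref{rh}) they give, for $\vartheta\leq\frac14$,
\[ \Big(\avint_{\ID_\vartheta}|Du-B'|^2\Big)^{1/2}\leq C\vartheta E+C\vartheta^{-2}E^{4/3}. \]
Choose $\vartheta$ and then $\varepsilon$ small. The excess halves at each step of the iteration, and the reference matrices stay within $C\varepsilon$ of $B$. Doing this at each point of $\ID(z,3r/4)$ gives a H\"older estimate for $Du$ by Campanato's criterion. The Schauder estimates complete the proof. \hfill$\Box$

\subsection{Blow-up.}

Fix $z_0\in\Omega$ and put $\mathfrak m(r)=\max_{|z-z_0|\leq r}|U(z)-U(z_0)|$. This is positive, since a quasiregular map that is constant on an open set is constant. Near $z_0$ each nonconstant $f_e-f_e(z_0)$ is a power of a quasiconformal map. Quasisymmetry therefore gives $\mathfrak m(2r)\leq C\mathfrak m(r)$ for small $r$. By Lemma \ref{cpt}(a), along a subsequence of any sequence $r\to0$ the maps
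\[ U_r(z)=\frac{U(z_0+rz)-U(z_0)}{\mathfrak m(r)} \]
converge to a nonconstant entire solution $V$, with first component $v$. By Lemma \ref{hur}(a), each map $f_e$ formed from $V$ is either constant or unbranched on $\IC\setminus\{0\}$.

We claim that $v$ takes its values in a plane. Apply Lemma \ref{cpt}(b) at a Lebesgue point where $Dv\neq0$. This yields a disk, not containing $0$, on which $V$ is smooth and $Dv$ has constant positive rank. Let $z_1$ be in this disk and let $e$ be orthogonal to the range of $Dv(z_1)$. Then $Df_e(z_1)=0$.

If $D^2f_e(z_1)\neq0$, the rescalings of $f_e$ at $z_1$ converge to a nonzero homogeneous quadratic map. That map is quasiregular and even, so it is branched at the origin, which contradicts Lemma \ref{hur}(a). Hence $e\cdot D^2v(z_1)=0$ for all such $e$ and $z_1$, and the range of $Dv$ is constant on the disk. For $e$ orthogonal to this range, $f_e$ is constant on the disk and so on $\IC$. This proves the claim.

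By Theorem \ref{main1}, $V$ is $C^1$. By (\ref{crit}), $Dv\neq0$ on $\IC\setminus\{0\}$. If $Dv(0)\neq0$ for some blow-up, then strong convergence and Lemma \ref{cpt}(b) show that $u$ is smooth near $z_0$ with $Du(z_0)\neq0$.

Suppose instead that $Dv(0)=0$, and so $DV(0)=0$, for every blow-up. Strong convergence and Lemma \ref{cpt}(b), applied at points of the unit circle, show that $u$ is smooth with $Du\neq0$ in a punctured neighbourhood of $z_0$. They also give
\begin{equation}\label{ann}
|Du|\leq C\,\mathfrak m(r)/r,\qquad |D^2u|\leq C\,\mathfrak m(r)/r^2\qquad\mbox{on } |z-z_0|=r .
\end{equation}

Moreover there is $\vartheta_0>0$ such that, for each small $r$, some $\vartheta\in[\vartheta_0,\frac12]$ satisfies
\[ \mathfrak m(\vartheta r)\leq\tfrac12\vartheta\,\mathfrak m(r). \]
Otherwise some blow-up would have $\max_{|z|\leq\vartheta}|V|\geq\vartheta/2$ for all $\vartheta\leq\frac12$, contrary to $DV(0)=0$. Iteration gives $\mathfrak m(r)\leq Cr^{1+\alpha}$ for some $\alpha\in(0,1)$.

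By (\ref{ann}), $Du(z_0)=0$ and $u\in W^{2,p}$ near $z_0$ for $p<2/(1-\alpha)$. Stationarity follows from the chain rule, as in \S\ref{par}. \hfill$\Box$

\end{document}
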